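\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathop{\rm R}\nolimits}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\noproof}{\hfill$\square$}

\title{\bf Graphs with high odd girth and\\ low independence numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each fixed $\ell$, graphs on $n$ vertices with no odd cycle of length at most $2\ell+1$ and with independence number $n^{\ell/(\ell+1)+o(1)}$ are constructed. This determines the exponent of every odd cycle-complete Ramsey number: $\R(C_{2\ell+1},K_k)=k^{1+1/\ell-o(1)}$, as predicted by Conlon, Mattheus, Mubayi, and Verstra\"ete.
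\end{abstract}

\section{Background.}
\label{S:bg}

The {\sl odd girth\/} of a graph is the length of its shortest odd cycle. The triangle free graphs are those of odd girth at least~5, and raising this bound gives a descending sequence of classes of triangle free graphs. For each of these classes, this article finds how low the independence number of a graph on $n$ vertices can be, up to a factor $n^{o(1)}$.

For the largest class, Radziszowski and Kreher \cite{RK} and Backelin \cite{B} studied the least number of edges which permits a given order and a given independence number. These {\sl e-numbers\/} are finite precisely as long as the order is below the corresponding Ramsey number $\R(3,k)$. Their results are exact, and concern graphs whose order is a small multiple of the independence number. At the other end of the range, the exponent in $\R(3,k)=k^{2-o(1)}$ goes back to Erd\H os \cite{E61}, and the order of magnitude was settled by Kim \cite{K}.

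As soon as pentagons are forbidden, even the exponent has been unknown. Let $\R(C_{2\ell+1},K_k)$ be the least $n$ such that every graph on $n$ vertices has a cycle of length $2\ell+1$ or an independent set of size $k$. The upper bound
\begin{equation}
\label{E:up}
\R(C_{2\ell+1},K_k)=O\bigl(k^{1+1/\ell}\bigr)
\end{equation}
stems from work of Erd\H os in 1959 \cite{E59} and of Erd\H os, Faudree, Rousseau, and Schelp in 1978 \cite{EFRS}. Sudakov \cite{Su} and Li and Zang \cite{LZ} saved a factor $(\log k)^{1/\ell}$.

From below, Spencer \cite{Sp} obtained the exponent $1+1/(2\ell-1)$ in 1977. This was raised for $C_5$ and $C_7$ by Mubayi and Verstra\"ete \cite{MV}, and further by Conlon, Mattheus, Mubayi, and Verstra\"ete \cite{CMMV}. For the longer odd cycles it was raised by Campos, Jenssen, Michelen, Pfender, and Sahasrabudhe \cite{CJMPS}. Both \cite{CMMV} and \cite{CJMPS} predict that (\ref{E:up}) has the correct exponent; in \cite{CMMV}, this is supported by a deduction from a conjecture on dense bipartite graphs of high girth. We prove the prediction unconditionally, for every $\ell$. The exponents compare as follows.
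$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cccc}
&C_5&C_7&C_9&C_{2\ell+1}\ (\ell\ge4)\\ \hline
\hbox{lower bounds in \cite{CMMV,CJMPS}}&10/7&5/4&15/13&1+2/(4\ell-3)\\
\hbox{true value (corollary~\ref{C:R})}&3/2&4/3&5/4&1+1/\ell
\end{array}
$$
For cliques in place of cycles, the corresponding problem was recently solved by Brada\v c \cite{Br}, by quite different means.

Our graphs avoid all odd cycles of length at most $2\ell+1$ at once, have nearly as few edges as Tur\'an's theorem allows, and are defined without random choices. They also yield the exponents for the e-numbers, for the largest chromatic number at a given odd girth, and for the Ramsey numbers with several odd cycles.

\smallskip
The construction has two parts. The first is a geometry in which every closed walk of length at most $2\ell+1$ cancels in each direction separately. Its points are tuples of integer vectors with a fixed Gram matrix. This extends the sphere construction of Behrend \cite{Be}, as used by Ruzsa and Szemer\'edi \cite{RS}; prescribed inner products were used for a related purpose by Gowers and Janzer \cite{GJ}. Its lines have directions on the moment curve, as in Wenger's graphs \cite{W}.

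The second part is a recursion, in which each step lengthens the shortest odd cancellation by two, at a small cost in the independence number. Building in steps while keeping track of the independence number is in the spirit of the stitches in \cite[section~3]{B}, although the steps here are of another kind.

\section{Fundamental concepts and notation.}

\subsection{Basics.}
Graphs are finite and simple. We write $n(G)$, $e(G)$, $\alpha(G)$, and $\Delta(G)$ for the number of vertices, the number of edges, the independence number, and the maximal valency of $G$. Logarithms have base~2.

The integer $\ell\ge1$ is fixed, and implied constants may depend on it. The construction has three further parameters, the positive integers $d$, $w$, and $m$, which remain arbitrary until section~\ref{S:prf}. Put
\begin{equation}
\label{E:par}
M=2^w,\qquad B=mdw,\qquad L=(B+1)^\ell,\qquad T=\bigl((L+1)M\bigr)^{\ell d}.
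\end{equation}

\subsection{Letters and lines.}
Consider the tuples $x=(x_0,\ldots,x_\ell)$ of vectors $x_i\in\{0,\ldots,M-1\}^d$, and classify them by their Gram matrices $\bigl(\ip{x_i}{x_j}\bigr)_{0\le i,j\le\ell}$, taken with the standard inner product. Let $A$ be a largest class. Its members are called {\sl letters}.

A {\sl direction\/} is an integer $t$ with $1\le t\le L$. Two letters $x$ and $y$ are {\sl $t$-aligned\/} if
$$y-x=(c,\,tc,\,t^2c,\ldots,t^\ell c)$$
for some $c\in\Z^d$. Necessarily $c=y_0-x_0$, and $c=0$ is allowed. For each $t$ this is an equivalence relation on $A$, whose classes are the {\sl $t$-lines}. Two different letters are $t$-aligned for at most one $t$.

\begin{lemma}
\label{L:count}
With $\gamma=\binom{\ell+2}2$,
$$M^{(\ell+1)d}(dM^2)^{-\gamma}\le|A|\le M^{(\ell+1)d}.$$
For each direction $t$, there are at most $T$ $t$-lines, each with at most $M^d$ letters.
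\end{lemma}

\begin{proof}
There are $M^{(\ell+1)d}$ tuples, and a Gram matrix is given by $\gamma$ non-negative integers less than $dM^2$.

The $t$-line through $x$ is determined by the $\ell$ vectors $x_i-tx_{i-1}$, $1\le i\le\ell$. Each of their coordinates lies between $-t(M-1)$ and $M-1$, and so has at most $(L+1)M$ possible values. Within its line, $x$ is determined by $x_0$.
\end{proof}

Let $x$ and $y$ be different letters on a common line, and let $c=y_0-x_0$. The {\sl sort\/} of $\{x,y\}$ is the pair $(j,\nu)$, where $j$ is the index of the first non-zero coordinate of $c$, and $2^\nu$ is the highest power of~2 which divides that coordinate. It does not depend on the order of $x$ and $y$. Since $1\le j\le d$ and $0\le\nu<w$, there are $dw$ possible sorts. The sum of an odd number of odd multiples of $2^\nu$ is not zero, which gives

\begin{lemma}
\label{L:sort}
If $g$ is odd and the pairs $\{x^1,y^1\},\ldots,\{x^g,y^g\}$ all have the same sort, then $\sum_{i=1}^g(y^i-x^i)\ne0$.\noproof
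\end{lemma}

\subsection{Labels and balance.}
A {\sl word\/} of length $h$ is an element $u=(u^1,\ldots,u^h)$ of $A^h$. We always assume $0\le h\le m$. A {\sl labelled graph\/} of length $h$ is a graph with vertex set $A^h$, in which each edge $\{u,v\}$ carries one {\sl label}. The label is a sequence $(t_1,\ldots,t_h)$ of directions, such that $u^j$ and $v^j$ are $t_j$-aligned for every position $j$. A {\sl palette\/} for the graph is a set of directions containing all entries of all its labels. The labelled graph of length~0 consists of a single vertex.

Consider a list $(u_1,v_1),\ldots,(u_g,v_g)$ of oriented edges in a labelled graph. Repetitions are allowed, and the edges need not form a walk. The list is {\sl balanced\/} if, for every position $j$ and every direction $t$,
\begin{equation}
\label{E:bal}
\sum_i\,(v_i^j-u_i^j)=0,
\end{equation}
where the sum runs over those $i$ for which the label of $\{u_i,v_i\}$ has the entry $t$ in position~$j$. The ends of an edge differ in some position, whence we have

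\begin{lemma}
\label{L:one}
No balanced list consists of exactly one edge.\noproof
\end{lemma}

A labelled graph is {\sl $p$-firm\/} if each balanced list of odd length has length at least $2p+3$. By lemma~\ref{L:one}, all labelled graphs are 0-firm.

\subsection{E-numbers.}
Let ${\rm e}_\ell(k+1;n)$ be the least $e(G)$ among the graphs $G$ with $n(G)=n$ and $\alpha(G)\le k$ which have no odd cycle of length at most $2\ell+1$. If there is no such graph, its value is $\infty$. For $\ell=1$ this is the number ${\rm e}(3,k+1;n)$ of \cite{B}.

\section{Weaving graphs step by step.}
\label{S:step}

We use a single operation on labelled graphs. Fix a length $h$ and a direction $t$. Suppose that, for each position $i\in\{1,\ldots,h\}$ and each sort $s$, we are given a labelled graph $G_{i,s}$ of length $i-1$ with a palette $P_{i,s}$. Suppose also that these palettes are pairwise disjoint, and that none of them contains $t$.

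The {\sl weave\/} of the {\sl threads\/} $G_{i,s}$ along $t$ is the following labelled graph of length $h$. Two words $u,v\in A^h$ form an edge of {\sl type\/} $(i,s)$ if
\begin{itemize}
\item[(W1)] their prefixes $(u^1,\ldots,u^{i-1})$ and $(v^1,\ldots,v^{i-1})$ are adjacent in $G_{i,s}$;
\item[(W2)] $u^j$ and $v^j$ are $t$-aligned for all $j\ge i$; and
\item[(W3)] $u^i\ne v^i$, and $\{u^i,v^i\}$ has sort $s$.
\end{itemize}
There are no other edges. The label of such an edge is the label of the edge in (W1), followed by $h-i+1$ copies of $t$.

Each edge has just one type, so that its label is well defined. Indeed, by (W1), the first position in which $u$ and $v$ differ comes before $i$. The two letters in that position are aligned in only one direction, and this direction belongs to $P_{i,s}$ and to none of the other palettes.

\smallskip
Now let $0\le p\le\ell$, and let $P$ be a set of $(B+1)^p$ directions. The {\sl cloth\/} $W(p,h,P)$ of {\sl depth\/} $p$ is a labelled graph of length $h$ with palette $P$, defined by recursion on $p$.

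If $p=0$, then $P=\{t\}$ for some $t$. Join two different words if they are $t$-aligned in every position, and give each edge the label $(t,\ldots,t)$.

If $p\ge1$, then let $t=\min P$. There are $hdw\le B$ types, and
$$|P\setminus\{t\}|=(B+1)^p-1\ge B(B+1)^{p-1}.$$
We can therefore take disjoint sets $P_{i,s}\subseteq P\setminus\{t\}$ of size $(B+1)^{p-1}$, one for each type; say, consecutive blocks, in the lexicographic order of the types. Let $W(p,h,P)$ be the weave along $t$ of the threads
$$G_{i,s}=W(p-1,\,i-1,\,P_{i,s}).$$

The graph which we are after is
\begin{equation}
\label{E:W}
W=W(\ell,\,m,\,\{1,\ldots,L\}).
\end{equation}

\section{The main result.}
\label{S:thm}

From earlier work, we need only the following facts from \cite{EFRS}; see also \cite{Su}. They serve to show that the construction is sharp.

\begin{proposition}[Erd\H os, Faudree, Rousseau, Schelp]
\label{P:EFRS}
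Let $G$ be a graph without a cycle of length $2\ell+1$. If $1\le h\le\ell$, and $S$ is the set of vertices at distance exactly $h$ from some given vertex, then $S$ has an independent subset of size at least $|S|/(2\ell-1)$. Moreover, $\alpha(G)=\Omega\bigl(n(G)^{\ell/(\ell+1)}\bigr)$; that is, {\rm(\ref{E:up})} holds.\noproof
\end{proposition}

Put
$$\psi(n)=2^{(\log n)^{2/3}(\log\log n)^{1/3}},$$
and note that $\psi(n)=n^{o(1)}$.

\begin{theorem}
\label{T:1}
For every $\ell\ge1$ there is a constant $C>0$ such that, for all sufficiently large $n$, some graph $G$ on $n$ vertices has the following properties.
\begin{itemize}
\item[$(a)$] $G$ contains none of the cycles $C_3,C_5,\ldots,C_{2\ell+1}$.
\item[$(b)$] $\alpha(G)\le n^{\ell/(\ell+1)}\,\psi(n)^C$.
\item[$(c)$] $\Delta(G)\le n^{1/(\ell+1)}\,\psi(n)^C$.
\end{itemize}
Such a graph can be computed deterministically in time polynomial in $n$.
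\end{theorem}

The graph $G$ will be an induced subgraph of $W$. The proof occupies the next two sections. Here are three consequences.

\begin{corollary}
\label{C:R}
For every fixed $\ell\ge1$,
$$k^{1+1/\ell}\,\psi(k)^{-O(1)}\le\R(C_{2\ell+1},K_k)\le O\bigl(k^{1+1/\ell}\bigr).$$
In particular, $\R(C_{2\ell+1},K_k)=k^{1+1/\ell-o(1)}$. The same bounds hold if all odd cycles of length at most $2\ell+1$ are forbidden.
\end{corollary}

\begin{proof}
The upper bound is (\ref{E:up}). For the lower one, let $k$ be large, and apply the theorem with $n=\lfloor k^{1+1/\ell}\psi(k)^{-5C}\rfloor$. Then $n\le k^2$, whence $\psi(n)\le\psi(k)^2$. Since $\ell/(\ell+1)\ge1/2$, property $(b)$ gives $\alpha(G)\le k\,\psi(k)^{-5C/2+2C}<k$.
\end{proof}

Thus ${\rm e}_\ell(k+1;n)$ becomes infinite when $n/k$ reaches $k^{1/\ell-o(1)}$. Almost all the way up to that point, it stays close to the Tur\'an bound.

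\begin{corollary}
\label{C:e}
Fix $\ell$ and $0<\varepsilon<1/\ell$, and write $a=n/k$. If $a\to\infty$ subject to $a\le k^{1/\ell-\varepsilon}$, then
$${\rm e}_\ell(k+1;n)=k\,a^{2+o(1)}.$$
\end{corollary}

\begin{proof}
By Tur\'an's theorem, at least $n(a-1)/2$ edges are needed. Conversely, fix $0<\delta<\varepsilon$, and take $G$ from the theorem, with $n_0=\lceil a^{\ell+1+\delta}\rceil$ vertices. For large $a$ we have $\alpha(G)\le n_0/(2a)$ and $\Delta(G)\le a^{1+\delta}$. Moreover, $k\ge a^{\ell+\varepsilon}$, whence $n\ge n_0$. Take $\lceil n/n_0\rceil\le2n/n_0$ disjoint copies of $G$, and delete all but $n$ vertices. The remaining graph has independence number at most $n/a=k$, and at most $ka^{2+\delta}$ edges.
\end{proof}

A graph has property $(a)$ if and only if all its balls of radius $\ell$ induce bipartite graphs. Alon and Ben-Eliezer \cite{AB} proved that, for fixed $c\ge3$, the largest chromatic number of a graph on $n$ vertices with $c$-colourable balls of radius $\ell$ is $n^{1/(\ell+1)}$, up to logarithmic factors. We get the same exponent in the remaining case $c=2$.

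\begin{corollary}
\label{C:chi}
The largest chromatic number of a graph on $n$ vertices without odd cycles of length at most $2\ell+1$ is $n^{1/(\ell+1)-o(1)}$.
\end{corollary}

\begin{proof}
The graph in the theorem needs at least $n/\alpha(G)$ colours. Conversely, by proposition~\ref{P:EFRS}, half of the vertices of any such graph can be covered by $O(n^{1/(\ell+1)})$ independent sets. Repeat this on the remaining vertices, and sum the geometric series.
\end{proof}

\section{Preparatory results.}

Three lemmata are needed. The first shows that short cycles are balanced, and is the only place where the Gram matrix is used. The other two describe what a weave does to the firmness and to the independence number.

\begin{lemma}
\label{L:rigid}
Let $g\le2\ell+1$, and let $y^0,y^1,\ldots,y^g=y^0$ be letters such that
$$y^i-y^{i-1}=(c_i,\,t_ic_i,\ldots,t_i^\ell c_i)\qquad(i=1,\ldots,g),$$
with $c_i\in\Z^d$ and directions $t_i$. Then $\sum_{i:\,t_i=t}c_i=0$ for every direction $t$.

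Consequently, in any labelled graph, the oriented edges of a closed walk of length at most $2\ell+1$ form a balanced list.
\end{lemma}

\begin{proof}
For a letter $x$ and a real polynomial $f=\sum_{j=0}^\ell f_jX^j$ of degree at most $\ell$, put
$$x[f]=\sum_{j=0}^\ell f_jx_j\in\mathbf{R}^d.$$
All letters have the same Gram matrix. Hence, for any two such polynomials $f$ and $f^*$, the number
\begin{equation}
\label{E:Q}
Q(f,f^*)=\ip{x[f]}{x[f^*]}
\end{equation}
is the same for all $x\in A$. The assumption on the steps gives
\begin{equation}
\label{E:step}
y^i[f]-y^{i-1}[f]=f(t_i)\,c_i.
\end{equation}

Steps with $c_i=0$ may be omitted, so assume that there are none. We claim that then no direction occurs exactly once among $t_1,\ldots,t_g$.

Suppose that one does. After a cyclic renumbering, it is $t_g$. Put $r=\lfloor(g-1)/2\rfloor$, and
$$f=\prod_{i=1}^{r}\frac{X-t_i}{t_g-t_i},\qquad
f^*=\prod_{i=r+1}^{g-1}\frac{X-t_i}{t_g-t_i}.$$
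Since $g-1\le2\ell$, both polynomials have degree at most $\ell$. Both take the value~1 at $t_g$. Write $y=y^{g-1}$ and $c=c_g$. By (\ref{E:step}) for the last step,
\begin{equation}
\label{E:last}
y^0[f]=y[f]+c\qquad\hbox{and}\qquad y^0[f^*]=y[f^*]+c.
\end{equation}
By (\ref{E:step}) for the other steps, $y^r[f]=y^0[f]$ and $y^r[f^*]=y[f^*]$. Evaluating (\ref{E:Q}) at the letter $y^r$, we thus get
$$Q(f,f^*)=\ip{y[f]+c}{y[f^*]}=Q(f,f^*)+\ip{c}{y[f^*]}.$$
So $c$ is orthogonal to $y[f^*]$. But then, by (\ref{E:Q}) and (\ref{E:last}),
$$Q(f^*,f^*)=\bigl\|y^0[f^*]\bigr\|^2=\bigl\|y[f^*]\bigr\|^2+\|c\|^2=Q(f^*,f^*)+\|c\|^2,$$
which contradicts $c\ne0$. This proves the claim.

By the claim, at most $\lfloor g/2\rfloor\le\ell$ different directions occur. If $t$ is one of them, there is therefore a polynomial of degree at most $\ell$ which is 1 at $t$ and 0 at the others. Summing (\ref{E:step}) over all $i$ for that polynomial gives $\sum_{i:\,t_i=t}c_i=0$.

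For the last statement, apply this to each position of the words in the walk, with the directions supplied by the labels.
\end{proof}

\begin{lemma}
\label{L:firm}
Let $p\ge1$. A weave of $(p-1)$-firm threads is $p$-firm.
\end{lemma}

\begin{proof}
Let the weave be along $t$, and consider a balanced list of odd length in it. For each type $(i,s)$, take the edges of that type in the list, and replace their ends by their prefixes of length $i-1$. By (W1), the result is a list $\Lambda_{i,s}$ of oriented edges in $G_{i,s}$.

Each $\Lambda_{i,s}$ is balanced. Indeed, a direction $t'\in P_{i,s}$ occurs only in labels of edges of type $(i,s)$. Thus, for $j<i$, the sum (\ref{E:bal}) for $j$ and $t'$ is the same for $\Lambda_{i,s}$ as for the whole list. For directions outside $P_{i,s}$, the sums for $\Lambda_{i,s}$ are empty.

Some $\Lambda_{i,s}$ has odd length, and this length is at least $2p+1$, since $G_{i,s}$ is $(p-1)$-firm. Suppose that all edges in the list had this type $(i,s)$. Then all their labels would have the entry $t$ in position $i$, and by (W3) all their pairs of letters in that position would have sort~$s$. By lemma~\ref{L:sort}, (\ref{E:bal}) would fail for position $i$ and direction $t$.

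Hence $\Lambda_{i',s'}$ is non-empty for some other type $(i',s')$. It is balanced, and so has at least two edges, by lemma~\ref{L:one}. The whole list therefore has length at least $2p+3$.
\end{proof}

The last lemma is proved by exposing one position at a time and counting the branchings, much as in the usual inductive proof of the Sauer--Shelah lemma.

\begin{lemma}
\label{L:alpha}
Let $G$ be a weave of length $h\le m$, and let $K\ge1$. If $\alpha(G_{i,s})\le KT^{i-1}$ for all threads, then
$$\alpha(G)\le mM^{2d}K\,T^h.$$
\end{lemma}

\begin{proof}
Let the weave be along $t$, and write $\overline x$ for the $t$-line through the letter $x$. For $u\in A^h$ and $0\le i\le h$, put
$$\pi_i(u)=\bigl(u^1,\ldots,u^i,\,\overline{u^{i+1}},\ldots,\overline{u^h}\bigr).$$
Let $I$ be an independent set in $G$, and let $N_i=|\pi_i(I)|$. Then $N_h=|I|$, while $N_0\le T^h$ by lemma~\ref{L:count}.

Fix $i\ge1$. Replacing the $i$th letter by its line maps $\pi_i(I)$ onto $\pi_{i-1}(I)$. A fibre of size $b$ contributes $b-1\le\binom b2$ to $N_i-N_{i-1}$. Thus $N_i-N_{i-1}$ is at most the number of 2-subsets of $\pi_i(I)$ of the form
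\begin{equation}
\label{E:pair}
\bigl\{(z,x,\sigma),\,(z,y,\sigma)\bigr\},
\end{equation}
where $z\in A^{i-1}$, the letters $x\ne y$ are $t$-aligned, and $\sigma$ is a sequence of $h-i$ $t$-lines.

By lemma~\ref{L:count}, there are at most $\frac12TM^{2d}$ choices of $\{x,y\}$, and at most $T^{h-i}$ choices of $\sigma$. Fix both, let $s$ be the sort of $\{x,y\}$, and let $Z$ be the set of all $z$ for which (\ref{E:pair}) is contained in $\pi_i(I)$.

The set $Z$ is independent in $G_{i,s}$. For, if $z,z'\in Z$ were adjacent there, we could choose $u,v\in I$ with
$$\pi_i(u)=(z,x,\sigma)\qquad\hbox{and}\qquad\pi_i(v)=(z',y,\sigma).$$
These two words would satisfy (W1), (W2), and (W3), and so be adjacent in $G$.

Hence $|Z|\le KT^{i-1}$, and
$$N_i-N_{i-1}\le\tfrac12TM^{2d}\cdot T^{h-i}\cdot KT^{i-1}=\tfrac12M^{2d}K\,T^h.$$
Summing over $i$, and using $M\ge2$, we get
$$|I|\le\bigl(1+\tfrac12hM^{2d}K\bigr)T^h\le mM^{2d}K\,T^h.\eqno\qedhere$$
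\end{proof}

\section{The proof of the theorem.}
\label{S:prf}

We first show, by induction on $p$, that every cloth $G$ of depth $p$ and length $h$ is $p$-firm, has at most $B^p$ different labels, and satisfies
\begin{equation}
\label{E:ind}
\alpha(G)\le(mM^{2d})^p\,T^h.
\end{equation}

A cloth of depth~0 is 0-firm by lemma~\ref{L:one}, and has at most one label. By lemma~\ref{L:count}, it is a disjoint union of at most $T^h$ cliques, which gives (\ref{E:ind}).

A cloth of depth $p\ge1$ is a weave of at most $B$ cloths of depth $p-1$. It is $p$-firm by lemma~\ref{L:firm}, and it satisfies (\ref{E:ind}) by lemma~\ref{L:alpha} with $K=(mM^{2d})^{p-1}$. Each of its labels is determined by a type and a label of the corresponding thread, whence there are at most $B\cdot B^{p-1}$ of them. This completes the induction.

\smallskip
Now consider the graph $W$ in (\ref{E:W}). By lemma~\ref{L:rigid}, an odd cycle of length at most $2\ell+1$ in $W$ would give a balanced list of the same length. Since $W$ is $\ell$-firm, there is no such list. Thus
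\begin{equation}
\label{E:girth}
W\hbox{ contains none of }C_3,C_5,\ldots,C_{2\ell+1}.
\end{equation}
A given word lies in at most $(M^d)^m$ edges with a given label, since each letter of the other end must lie on a prescribed line. Hence
\begin{equation}
\label{E:three}
n(W)=|A|^m,\qquad\alpha(W)\le(mM^{2d})^\ell\,T^m,\qquad\Delta(W)\le LM^{dm}.
\end{equation}

\smallskip
It remains to choose the parameters. For $m\ge2$, let $W_m$ be the graph obtained with
$$d=m\qquad\hbox{and}\qquad w=\lceil m\log m\rceil.$$
Then $\log(L+1)=O(\log m)$ by (\ref{E:par}), and $wm^2=m^3\log m+O(m^2)$. By lemma~\ref{L:count} and (\ref{E:three}),
\begin{align*}
\log n(W_m)&=(\ell+1)wm^2+O\bigl(m(w+\log m)\bigr)\\
&=(\ell+1)\,m^3\log m+O(m^2\log m),\\[2pt]
\log\alpha(W_m)&\le\ell(\log m+2wm)+\ell m^2\bigl(w+\log(L+1)\bigr)\\
&=\ell\,m^3\log m+O(m^2\log m),\\[2pt]
\log\Delta(W_m)&\le\log L+wm^2=m^3\log m+O(m^2\log m).
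\end{align*}

Given a large $n$, let $m$ be the least integer with $n(W_m)\ge n$, and let $G$ be the subgraph of $W_m$ induced by its lexicographically first $n$ words. Property $(a)$ follows from (\ref{E:girth}). Since $n(W_{m-1})<n\le n(W_m)$, and since $m^3\log m$ changes by $O(m^2\log m)$ when $m$ is lowered by one,
$$\log n=(\ell+1)\,m^3\log m+O(m^2\log m).$$
In particular, $m^2\log m=O(\log\psi(n))$. The bounds on $\alpha(W_m)$ and $\Delta(W_m)$ therefore give $(b)$ and~$(c)$.

Finally, $A$ can be found by listing all $M^{(\ell+1)d}=2^{O(m^2\log m)}=n^{o(1)}$ tuples, and $m$ by doing this for $2,3,\ldots$ in turn. The recursive definition of $W_m$ involves at most $L=(\log n)^{O(1)}$ cloths, so the adjacency of two given words can be decided in time $(\log n)^{O(1)}$. Hence $G$ can be written down in time $n^{2+o(1)}$.\noproof

\section{Ramsey numbers beyond two colours.}
\label{S:disc}

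Let $\R(C_{2\ell_1+1},\ldots,C_{2\ell_r+1},K_k)$ be the least $N$ such that every colouring of the edges of $K_N$ with $r+1$ colours contains a $C_{2\ell_i+1}$ of colour $i$ for some $i\le r$, or a $K_k$ of colour $r+1$. When all the cycles are triangles, its exponent was determined by Alon and R\"odl \cite{AR}. For earlier lower bounds with longer cycles, see \cite{AR} and \cite{XG}. The method of Alon and R\"odl, which superimposes random blow-ups, turns theorem~\ref{T:1} into a sharp lower bound in all cases. The matching upper bound adapts the argument in \cite{EFRS}.

\begin{theorem}
\label{T:2}
For fixed positive integers $\ell_1,\ldots,\ell_r$,
$$\R(C_{2\ell_1+1},\ldots,C_{2\ell_r+1},K_k)=k^{1+1/\ell_1+\cdots+1/\ell_r-o(1)}.$$
\end{theorem}

\begin{proof}
Here, implied constants may depend on $\ell_1,\ldots,\ell_r$.

\smallskip
\underline{The lower bound}: Let $a=\lfloor k/(2r\log k)\rfloor$. By corollary~\ref{C:R}, for each $i$ there is a graph $G_i$ without odd cycles of length at most $2\ell_i+1$, with $\alpha(G_i)\le a$, and with $n_i=k^{1+1/\ell_i-o(1)}$ vertices. We may assume $n_i\le k^2$. Then $G_i$ has at most $n_i^a\le2^{k/r}$ non-empty independent sets. Put
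$$N=\Bigl\lfloor\frac k6\prod_{i=1}^r\frac{n_i}a\Bigr\rfloor=k^{1+1/\ell_1+\cdots+1/\ell_r-o(1)},$$
and choose maps $\phi_i\colon V(K_N)\to V(G_i)$ independently and uniformly at random. Give the edge $\{u,v\}$ the least colour $i$ for which $\phi_i(u)$ and $\phi_i(v)$ are adjacent in $G_i$, and the colour $r+1$ if there is no such $i$.

A $C_{2\ell_i+1}$ of colour $i$ would be mapped to a closed walk of length $2\ell_i+1$ in $G_i$. Such a walk contains an odd cycle of at most that length, so this cannot happen. A $k$-set spans a clique of colour $r+1$ only if each $\phi_i$ maps it into an independent set. The expected number of such $k$-sets is thus at most
$$\binom Nk\prod_{i=1}^r2^{k/r}\Bigl(\frac a{n_i}\Bigr)^k
<\Bigl(\frac{3N}k\cdot2\prod_{i=1}^r\frac a{n_i}\Bigr)^k\le1,$$
and some choice of the maps yields none.

\smallskip
\underline{The upper bound}: We prove the bound $O(k^{1+1/\ell_1+\cdots+1/\ell_r})$ by induction on $r$. The case $r=0$ is trivial. Let $r\ge1$, and consider a colouring of $K_N$ with none of the forbidden subgraphs, where $N\ge4k$. Put $q_i=(4rk)^{1/\ell_i}$. Starting from $U=V(K_N)$, we perform the following round as long as $|U|\ge N/2$.

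The first $r$ colours form a graph on $U$ with independence number less than $k$. That graph has a vertex $v$ of valency at least $|U|/k-1\ge N/(4k)$. Choose a colour $i\le r$ in which $v$ has at least $N/(4rk)$ neighbours in $U$. Let $S_h$ be the set of vertices at distance $h$ from $v$ in the graph of colour $i$ on $U$. Since $|S_{\ell_i+1}|\le N\le q_i^{\ell_i}|S_1|$, there is a least $h\in\{1,\ldots,\ell_i\}$ with $|S_{h+1}|\le q_i|S_h|$. Then $|S_0|\le\cdots\le|S_h|$, whence
$$|S_0\cup\cdots\cup S_{h+1}|\le(\ell_i+1+q_i)\,|S_h|=O(q_i)\,|S_h|.$$
By proposition~\ref{P:EFRS}, $S_h$ has a subset of size at least $|S_h|/(2\ell_i-1)$ without edges of colour~$i$. Put this subset aside, and remove $S_0\cup\cdots\cup S_{h+1}$ from $U$. No edge of colour $i$ joins the subset to what remains of $U$.

When the process stops, there is a colour $i$ whose rounds have removed at least $N/(2r)$ vertices. The union of the subsets put aside in these rounds has $\Omega(N/q_i)$ vertices, and spans no edge of colour $i$. By the inductive assumption,
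$$N/q_i=O\bigl(k^{1+\sum_{j\ne i}1/\ell_j}\bigr),$$
which is the required bound.
\end{proof}

Several questions remain. The factor $\psi(k)^{O(1)}$ in corollary~\ref{C:R} is of Behrend type, and it would be interesting to know whether it can be replaced by a power of $\log k$, as it can for triangles. The method says nothing about even cycles, since lemma~\ref{L:sort} does not restrict balanced lists of even length. Lastly, corollary~\ref{C:e} concerns large ratios $n/k$, and leaves open the question in \cite{RK} and \cite[section~7]{B} of whether the limit of ${\rm e}_1(k+1;\lfloor ak\rfloor)/k$ is a piecewise linear function of $a$.

\end{document}
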